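# Debarre's ampleness conjecture with polynomial degree bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a general complete intersection of dimension $n$ and codimension at least $n$ has ample cotangent bundle once its degrees exceed a fixed polynomial in $n$. In the critical codimension $n$, the best previous bound was super-exponential. We also prove a quadratic lower bound there, so the threshold has polynomial growth. The same polynomial suffices for the almost ampleness of the logarithmic cotangent bundle of a general arrangement of at least $n$ hypersurfaces.

## 1. Introduction

We work over $\mathbb C$. We write $\mathbf P(V)$ for the bundle of lines in a vector bundle $V$, and $\xi$ for the class of $\mathcal O_{\mathbf P(V)}(1)$. Thus $V^\vee$ is ample if and only if $\xi$ is ample. Pullbacks of line bundles to $\mathbf P(V)$ are left implicit.

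### Previous results

Let $X\subset\mathbf P^N$ be a general complete intersection of dimension $n$, codimension $c=N-n$ and multidegree $(d_1,\dots,d_c)$. If $\Omega_X$ is ample, then $c\ge n$ by Schneider [Sch]. Debarre [Deb] conjectured the converse for large $d_i$. This was proved by Xie [Xie] and by Brotbek–Darondeau [BDa]. To our knowledge, the effective results are as follows.

| Range | Sufficient degree | Source |
|---|---|---|
| $c\ge n$ | $N^{N^2}$ | Xie [Xie] |
| $c\ge n$ | $16c^2(2N)^{2N+2c}$ | Deng [Den] |
| $n=2$, $c\ge2$ | $(8N+2)/(N-3)$ | Brotbek [Br1] |
| $c\ge 3n-2$, equal degrees | $2N+3$ | Brotbek [Br2] |
| $c\ge 2n-2$, $n\ge2$ | $O(n^2)$ | Coskun–Riedl [CR] |

Coskun and Riedl leave open the range $n\le c<2n-2$, where only super-exponential bounds were known.

There is also a logarithmic version. Let $D=\sum D_i$ be a simple normal crossing divisor on a smooth projective $n$-fold $Y$. Over $D_I=\bigcap_{i\in I}D_i$, the residues give a trivial quotient of $\Omega_Y(\log D)$ of rank $|I|$. This defines a subvariety
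$$R_I\cong D_I\times\mathbf P^{|I|-1}\subset\mathbf P(T_Y(-\log D)).$$
Following Brotbek–Deng [BDe], $\Omega_Y(\log D)$ is *almost ample* if the augmented base locus $\mathbf B_+(\xi)$ equals $R:=\bigcup_{0<|I|<n}R_I$. They proved this for $c\ge n$ general members of $|L^d|$, where $L$ is very ample and $d\ge(4n)^{n+2}$. They also showed that $c\ge n$ is necessary on $\mathbf P^n$.

### New results

Put
$$\Delta(n)=2^{35}(2n)^{95}.$$

**Theorem A.** *Let $M$ be a smooth projective variety of dimension $n+c$, with $c\ge n\ge1$. Let $L$ be very ample on $M$ and let $q\ge0$ be an integer. Suppose that at least $n$ of the positive integers $d_1,\dots,d_c$ are at least $(q+1)\Delta(n)$. If $X$ is the intersection of general members of $|L^{d_1}|,\dots,|L^{d_c}|$, then $\Omega_X\otimes L^{-q}$ is ample.*

**Theorem B.** *Let $Y$ be a smooth projective $n$-fold, $L$ very ample, $c\ge n$, and $d_1,\dots,d_c\ge\Delta(n)$. For general $D_i\in|L^{d_i}|$, the bundle $\Omega_Y(\log\sum D_i)$ is almost ample.*

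**Proposition C.** *Let $n\ge2$. If a smooth complete intersection of $n$ hypersurfaces of degree $d$ in $\mathbf P^{2n}$ has ample cotangent bundle, then $d>n^2-\frac n2+1$.*

So the degree threshold in the critical case of Debarre's conjecture lies between two polynomials in $n$. We do not determine the optimal exponent, and we have not tried to minimize ours. For small $n$, and for $c\ge2n-2$, the earlier bounds are numerically better.

### Method

Our argument has points in common with Angelini's approach to the Torelli problem for hypersurface arrangements [Ang, §§4–5]. She presents logarithmic vector fields as the kernel of a Jacobian map (Ancona's sequence), and treats the equations as linear conditions on a Veronese variety. In this way she determines the *unstable* hypersurfaces, those on which $T(-\log D)$ acquires a section.

We use the one-hypersurface case of that sequence, and consider curves in place of hypersurfaces, and line subbundles in place of sections. For suitable equations, a line subbundle of $T(-\log D_i)$ along a curve gives a hyperplane of controlled height through a point of a Veronese variety. The equations are of Fermat type with moving coefficients, and we pass to general equations by openness of ampleness. Both devices come from [Br2, BDa, Xie, BDe].

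Elimination on an $n$-dimensional Veronese variety costs a factor exponential in $n$. We therefore use a Veronese *curve* for each equation, attached to its own pencil. This is in the spirit of Bogomolov's product construction, described in [Deb]. It requires exactly $n$ pencils on $\mathbf P^n$ that control the degree of every curve with only polynomial loss. Their existence is the main new ingredient. The height $h$ is recalled in §2.

**Theorem D.** *For each $n\ge1$ there are homogeneous polynomials $P_1,Q_1,\dots,P_n,Q_n\in\mathbb C[x_0,\dots,x_n]$, all of the same degree $J$ with $1\le J\le2^{16}(2n)^2$, with the following property. For every smooth connected projective curve $C$ and every $x\in\mathbb C(C)^{n+1}$,*
$$h(x)\le(2n)^{88}\sum_{i=1}^n h\big(P_i(x),Q_i(x)\big).$$

There is no exceptional set: curves inside the base loci of the pencils are included.

To prove Theorem D, we place the coordinates on the leaves of a binary tree and use one pencil to merge two blocks of coordinates. We introduce a weighted height for which each merge loses only an absolute constant. The tree has depth about $\log_2n$, so the total loss is polynomial. The merging step combines two classical tools, Gaussian chaining (§3) and the length–area method of Ahlfors and Beurling (§4).

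## 2. Heights

Let $C$ be a smooth connected projective curve and $K=\mathbb C(C)$. A nonzero vector $y$ with entries in $K$ defines a morphism $[y]$ from $C$ to a projective space. Its height is
$$h(y)=\deg\,[y]^*\mathcal O(1)=-\sum_{p\in C}\min_i\operatorname{ord}_p y_i .$$
We put $h(0)=0$. The definition also applies to a tuple of sections of a line bundle. We use three standard facts.

**(H1)** If $y$ is a nonzero tuple of sections of a line bundle $A$, then $h(y)=\deg A-\deg Z$, where $Z$ is the divisor of common zeros of $y$.

**(H2)** If $\sum_j\theta_jw^j=0$ with $w,\theta_j\in K$ and $\theta=(\theta_j)\neq0$, then $h(w,1)\le h(\theta)$. Indeed, $T-w$ divides $\sum\theta_jT^j$. By Gauss's lemma, the heights of coefficient vectors add when polynomials are multiplied.

**(H3)** Normalize the Fubini–Study metric so that a line has area $\pi$. Let $g_y$ be its pullback by $[y]$, and put $g_0=0$. This is a smooth conformal pseudometric on $C$ of area $\pi h(y)$. Along a piecewise smooth path $\gamma$, one can choose unit vectors $v(t)$ spanning $[y](\gamma(t))$ with $\langle v',v\rangle=0$. For such a *horizontal lift*, $|v'|$ is the $g_y$-speed of $\gamma$.

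## 3. Linear forms along slowly moving vectors

Fix $l\ge0$. Index the standard basis $e_\nu$ of $\mathbb C^{2^l}$ by the binary words $\nu$ of length $|\nu|=l$. A *state* is a family $p=(p_\nu)_{|\nu|<l}$ of unit vectors $p_\nu=(\alpha_\nu,\beta_\nu)\in S^3\subset\mathbb C^2$. It determines unit vectors $v_\nu(p)\in\mathbb C^{2^l}$ by
$$v_\nu(p)=e_\nu\quad(|\nu|=l),\qquad v_\nu(p)=\alpha_\nu v_{\nu0}(p)+\beta_\nu v_{\nu1}(p)\quad(|\nu|<l).$$
Write $v(p)=v_\emptyset(p)$, and define
$$\operatorname{dist}(p,\tilde p)=\sum_{|\nu|<l}64^{|\nu|}\,|p_\nu-\tilde p_\nu| .$$
A sequence of states $p(1),\dots,p(J)$ is *slow* if
$$\sum_{j<J}\operatorname{dist}\big(p(j),p(j+1)\big)\le2^{-41}J.$$

**Lemma 1.** *For every integer $J\ge2^{16}4^l$ there are linear forms $\ell_1,\dots,\ell_J$ on $\mathbb C^{2^l}$ such that every slow sequence satisfies:*

1. *$|\ell_j(v(p(j)))|<1/20$ for at most $J/10$ indices $j$;*
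2. *$\sum_j|\ell_j(v(p(j)))|\le3J$.*

*Proof.* For $0\le i<l$, put $\varepsilon_i=2^{-25}16^{-i}$ and $W_i=2^{16}4^i$. Choose an $\varepsilon_i$-net in $S^3$ with at most $(3/\varepsilon_i)^4$ points. Cut $\{1,\dots,J\}$ into at most $2J/W_i$ intervals, each with at most $W_i$ elements. Call these the $i$-windows.

**Step 1: a finite set of sequences.** Call a sequence $\tilde p(1),\dots,\tilde p(J)$ *discrete* if, for each word $\nu$ of length $i<l$, the map $j\mapsto\tilde p_\nu(j)$ takes values in the $i$-th net and is constant on each $i$-window. The logarithm of the number of discrete sequences is at most
$$\sum_{i\ge0}2^i\cdot\frac{2J}{2^{16}4^i}\cdot4\log(3\cdot2^{25}16^i)=\frac{16J}{2^{16}}\log(48\cdot2^{25})<\frac J{100}.$$

**Step 2: choice of the forms.** Let the coefficients of the $\ell_j$ be independent standard complex Gaussians. For fixed unit vectors $w_j$, the variables $|\ell_j(w_j)|^2$ are independent and exponentially distributed with mean $1$. Since $\mathbb E\exp(|\ell_j(w_j)|^2/2)=2$, Markov's inequality gives
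$$\Pr\Big(\sum_j|\ell_j(w_j)|^2>4J\Big)\le2^J\exp(-2J)\le\exp(-J).$$
Let $Z$ be the number of $j$ with $|\ell_j(w_j)|<1/10$. Each of these events has probability at most $1/100$. Hence
$$\Pr(Z>J/20)\le5^{-J/20}\,\mathbb E\,5^Z\le5^{-J/20}(1.04)^J\le\exp(-J/25).$$
There are $2^{l+1}-1$ words of length at most $l$, and $2^{l+1}\exp(J/100-J/25)<1$. By a union bound we can fix the forms so that every discrete sequence satisfies
$$\sum_j|\ell_j(v_\nu(\tilde p(j)))|^2\le4J\quad\text{for all }|\nu|\le l,\tag{1}$$
$$\#\{j:|\ell_j(v(\tilde p(j)))|<1/10\}\le J/20.\tag{2}$$

**Step 3: approximation.** Let $p(j)$ be slow. For $|\nu|=i$, define $\tilde p_\nu$ on each $i$-window to be a net point within $\varepsilon_i$ of the first value of $p_\nu$ in that window. This gives a discrete sequence.

Put $\rho_\nu(j)=|p_\nu(j)-\tilde p_\nu(j)|\le2$. The total variation of $p_\nu$ is at most $2^{-41}64^{-i}J$, so
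$$\sum_j\rho_\nu(j)\le\varepsilon_iJ+W_i\,2^{-41}64^{-i}J=2\varepsilon_iJ,\qquad\sum_j\rho_\nu(j)^2\le4\varepsilon_iJ.\tag{3}$$

Let $\eta_\nu(j)=|\ell_j(v_\nu(p(j)))-\ell_j(v_\nu(\tilde p(j)))|$. It vanishes for $|\nu|=l$. For $|\nu|<l$, the recursion defining $v_\nu$ gives
$$\eta_\nu(j)\le\eta_{\nu0}(j)+\eta_{\nu1}(j)+\rho_\nu(j)\Big(|\ell_j(v_{\nu0}(\tilde p(j)))|^2+|\ell_j(v_{\nu1}(\tilde p(j)))|^2\Big)^{1/2}.$$
Iterate this inequality, sum over $j$, and apply Cauchy–Schwarz with (1) and (3). The result is
$$\sum_j\eta_\emptyset(j)\le\sum_{i<l}2^i(4\varepsilon_iJ)^{1/2}(8J)^{1/2}\le2^{-9}J.$$
So $\eta_\emptyset(j)>1/20$ for at most $J/20$ indices. With (2), this proves assertion 1. By (1) and Cauchy–Schwarz, the sum in assertion 2 is at most $2J+2^{-9}J\le 3J$. ∎

### The weighted height

For $y\in K^{2^l}$, let $y_\nu$ be the subvector formed by the coordinates whose index begins with $\nu$. Define
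$$\hat h(y)=\sum_{|\nu|<l}2^{14|\nu|}h(y_\nu),\qquad\hat g_y=2\sum_{|\nu|<l}2^{14|\nu|}g_{y_\nu}.$$
Then $h\le\hat h$, with equality for $l\le1$. The pseudometric $\hat g_y$ has area $2\pi\hat h(y)$. For $a,b\in K^{2^l}$, the concatenation $(a,b)\in K^{2^{l+1}}$ satisfies
$$\hat h(a,b)=h(a,b)+2^{14}\big(\hat h(a)+\hat h(b)\big).\tag{4}$$

**Lemma 2.** *Let $0\ne y\in K^{2^l}$, and let $\gamma$ be a piecewise smooth path in $C$. There is a path of states $p(t)$ such that $v(p(t))$ spans $[y](\gamma(t))$, and $\operatorname{dist}(p(t_1),p(t_2))$ is at most the $\hat g_y$-length of $\gamma|_{[t_1,t_2]}$ for all $t_1\le t_2$.*

*Proof.* If $y_\nu\ne0$, let $\Lambda_\nu$ be the line subbundle of $C\times\mathbb C^{2^l}$ generically spanned by $y_\nu$, with the other coordinates set to zero. If $y_\nu=0$, let $\Lambda_\nu$ be the constant line $\mathbb Ce_{\nu0\cdots0}$. The inclusion $\Lambda_\nu\subset\Lambda_{\nu0}\oplus\Lambda_{\nu1}$ holds generically, and hence everywhere.

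Choose horizontal unit sections $v_\nu(t)$ of $\Lambda_\nu$ along $\gamma$, with $v_\nu=e_\nu$ for $|\nu|=l$. Writing $v_\nu=\alpha_\nu v_{\nu0}+\beta_\nu v_{\nu1}$ defines the state $p(t)$. The four terms of
$$v_\nu'=\alpha_\nu'v_{\nu0}+\beta_\nu'v_{\nu1}+\alpha_\nu v_{\nu0}'+\beta_\nu v_{\nu1}'$$
are mutually orthogonal, so $|p_\nu'|\le|v_\nu'|$. Since $\sum_\nu4^{-|\nu|}\le2$, Cauchy–Schwarz gives
$$\sum_{|\nu|<l}64^{|\nu|}|p_\nu'|\le\Big(2\sum_{|\nu|<l}2^{14|\nu|}|v_\nu'|^2\Big)^{1/2}.$$
By (H3), the right side is the $\hat g_y$-speed of $\gamma$. Integrating proves the lemma. ∎

## 4. Construction of the pencils

For nonzero vectors $a,b$ over $K$, the function $s=\log(\|a\|/\|b\|)$ extends to a continuous map $C\to[-\infty,+\infty]$.

**Lemma 3.** *Let $g$ be a smooth conformal pseudometric on $C$ of area $\mathcal A$. Let $s_0<s_1$ be real numbers and let $\lambda>0$. Suppose that every piecewise smooth path from $\{s\le s_0\}$ to $\{s\ge s_1\}$ has $g$-length at least $\lambda$. Then*
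$$h(a,b)\le2h(a)+2h(b)+\frac{\mathcal A\,(s_1-s_0)}{2\pi\lambda^2}.$$

*Proof.* Put $H=h(a,b)$, $S=s_1-s_0$ and $U=\{s_0<s<s_1\}$. View $(a,b)$ as a tuple of sections, without common zeros, of a line bundle of degree $H$. Let $Z_a$ and $Z_b$ be the divisors of common zeros of $a$ and of $b$. By (H1), $\deg Z_a=H-h(a)$.

The Poincaré–Lelong formula gives the Laplacian of $s$ as a measure:
$$\tfrac1{2\pi}\nabla^2s=[Z_a]-[Z_b]+\mu_a-\mu_b.$$
Here $\mu_a,\mu_b$ are smooth nonnegative measures of total masses $h(a),h(b)$.

Let $f:C\to[0,1]$ be a Lipschitz function equal to $1$ on $\{s\le s_0\}$ and to $0$ on $\{s\ge s_1\}$. Then $f=1$ near $Z_a$, $f=0$ near $Z_b$, and $\nabla f=0$ almost everywhere outside $U$. Integration by parts gives
$$H-h(a)-h(b)\ \le\ -\frac1{2\pi}\int_U\langle\nabla f,\nabla s\rangle\ \le\ H.\tag{5}$$
The integrals here and below are conformally invariant.

First take $f=(s_1-s)/S$ on $U$. The upper bound in (5) gives $\int_U|\nabla s|^2\le2\pi SH$.

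Next take
$$f=\max\big(0,\,1-\lambda^{-1}\operatorname{dist}_g(\cdot,\{s\le s_0\})\big),$$
with $f=0$ if $\{s\le s_0\}$ is empty. By hypothesis, $f$ vanishes on $\{s\ge s_1\}$. It is $\lambda^{-1}$-Lipschitz for $g$, so $\int|\nabla f|^2\le\mathcal A/\lambda^2$. The lower bound in (5) and Cauchy–Schwarz give
$$H-h(a)-h(b)\le\Big(H\cdot\frac{\mathcal AS}{2\pi\lambda^2}\Big)^{1/2}\le\frac H2+\frac{\mathcal AS}{4\pi\lambda^2}.$$
Rearranging proves the lemma. ∎

The constant in the next proposition does not depend on $l$. This is what makes the final bound polynomial.

**Proposition 4.** *Let $l\ge0$ and $J\ge2^{16}4^{l+1}$. There are homogeneous polynomials $P,Q$ of degree $J$ on $\mathbb C^{2^l}\times\mathbb C^{2^l}$ such that, for every $C$ and all $a,b\in K^{2^l}$,*
$$\hat h(a,b)\le2^{88}\Big(\hat h(a)+\hat h(b)+h\big(P(a,b),Q(a,b)\big)\Big).$$
*If $a=0$ or $b=0$, the last term can be omitted.*

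*Proof.* If $a=0$ or $b=0$, then $h(a,b)=h(a)+h(b)$, and the claim follows from (4).

Let $\ell_j$ and $\ell_j'$, for $1\le j\le J$, be the forms given by Lemma 1 on $\mathbb C^{2^l}$ and on $\mathbb C^2$ respectively. Put $T=16J$. Define $P$ and $Q$ by the following identity in $u=(u_0,u_1)$:
$$u_0P(a,b)+u_1Q(a,b)=\sum_{i=1}^J\exp(-Ti^2)\,\ell_i'(u)\,\ell_i(a)^i\,\ell_i(b)^{J-i}.\tag{6}$$

Now let $a,b\in K^{2^l}$ be nonzero. Take $u=(Q(a,b),-P(a,b))$ if this vector is nonzero, and $u=(1,0)$ otherwise. Then (6) vanishes, and $\hat h(u)=h(P(a,b),Q(a,b))$. Put
$$g=\hat g_a+\hat g_b+\hat g_u,\qquad\Sigma=\hat h(a)+\hat h(b)+\hat h(u).$$
The area of $g$ is $2\pi\Sigma$.

**Claim.** *Every piecewise smooth path from $\{s\le2T\}$ to $\{s\ge2TJ\}$ has $g$-length at least $2^{-41}J$.*

Suppose that $\gamma$ is a shorter path. We will find a point on it at which one term of (6) is larger than all the others together.

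Choose times $t_1<\dots<t_J$ with $s(\gamma(t_j))=2Tj$. Apply Lemma 2 to $a$, $b$ and $u$, and sample at these times. We get three slow sequences of states. Let $a^{(j)},b^{(j)},u^{(j)}$ be the associated unit vectors.

A slow sequence remains slow if we shift its indices by an integer $k$, truncate it at one end and extend it constantly at the other. Part 2 of Lemma 1 therefore gives, for each $k$,
$$\sum_{j:\ 1\le j,\,j+k\le J}B_k(j)\le9J,\qquad B_k(j):=|\ell_{j+k}(a^{(j)})|+|\ell_{j+k}(b^{(j)})|+|\ell'_{j+k}(u^{(j)})|.$$
Put $B(j)=\sum_kk^{-2}B_k(j)$, summed over all $k\ne0$ with $1\le j+k\le J$. Then $\sum_jB(j)\le3\pi^2J<30J$. So $B(j)>60$ for at most $J/2$ indices.

Part 1 of Lemma 1, applied to the three sequences, excludes at most $3J/10$ further indices. Hence some $j$ satisfies
$$|\ell_j(a^{(j)})|,\ |\ell_j(b^{(j)})|,\ |\ell_j'(u^{(j)})|\ \ge\ \tfrac1{20},\qquad B_k(j)\le60k^2\quad(k\ne0).$$

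Rescale $(a,b)$ and $u$ so that each is regular and nonzero at $\gamma(t_j)$, and evaluate (6) there. At this point $\|a\|=\exp(2Tj)\|b\|\ne0$. The term of index $i=j+k$ thus has modulus
$$\|u\|\,\|b\|^J\exp(Tj^2-Tk^2)\,|\ell_i'(u^{(j)})|\,|\ell_i(a^{(j)})|^i\,|\ell_i(b^{(j)})|^{J-i}.$$
The term of index $j$ is nonzero. For $k\ne0$, the ratio of the term of index $j+k$ to it has modulus at most
$$\exp(-Tk^2)(1200k^2)^{J+1}\le\big(\exp(-16k^2)(1200k^2)^2\big)^J\le4^{-|k|}.$$
Since $\sum_{k\neq0}4^{-|k|}=2/3<1$, the sum (6) cannot vanish at this point. This contradiction proves the claim.

Now apply Lemma 3 with $\lambda=2^{-41}J$ and $s_1-s_0=2T(J-1)\le32J^2$. It gives
$$h(a,b)\le2h(a)+2h(b)+2^{87}\Sigma.$$
By (4), $\hat h(a,b)\le(2+2^{14}+2^{87})\Sigma\le2^{88}\Sigma$. ∎

**Proof of Theorem D.** Let $m=\lceil\log_2(n+1)\rceil$, so that $2^m\le2n$. Put $J=2^{16}4^m$. Place $x_0,\dots,x_n$ on $n+1$ leaves of the binary tree of depth $m$, and put zeros on the other leaves.

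Exactly $n$ nodes $\nu$ have one of these $n+1$ leaves below each of their two children. At each such node, take the pair given by Proposition 4 in the variables $(x_{\nu0},x_{\nu1})$. These are the pairs $(P_i,Q_i)$. At every other internal node, one of $x_{\nu0},x_{\nu1}$ is zero, so no pair is needed.

Vectors with one entry have height zero. Applying Proposition 4 from the leaves to the root gives
$$h(x)\le\hat h(x)\le2^{88m}\sum_{i=1}^nh\big(P_i(x),Q_i(x)\big).$$
Finally, $2^{88m}\le(2n)^{88}$. ∎

## 5. Logarithmic vector fields along curves

Let $Y$ be smooth and projective, with $L$ very ample. Let $E$ be the Atiyah bundle of $L$. Its local sections are the $\mathbb C^*$-invariant vector fields on the punctured affine cone over $Y$. There is an exact sequence
$$0\to\mathcal O_Y\to E\to T_Y\to0,$$
in which $\mathcal O_Y$ is spanned by the Euler field. The bundle $E$ is a subbundle of a direct sum of copies of $L$.

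Sections of $L^d$ are homogeneous functions on the cone. So a vector $\delta\in E_y$ sends a section $G$ of $L^d$ to an element $\delta G\in L^d_y$, and this action obeys the Leibniz rule. If $d\ge1$ and $D=\{G=0\}$ is a smooth divisor, we have the exact sequence
$$0\to T_Y(-\log D)\to E\xrightarrow{\ \delta\mapsto\delta G\ }L^d\to0.\tag{7}$$
To see this, write $\delta$ locally as a pair $(v,\phi)$ of a vector field and a function, so that $\delta G=v(G)+d\cdot\phi\, G$. The equation $\delta G=0$ says that $v$ is logarithmic, and it determines $\phi$. Surjectivity follows from the smoothness of $D$. On $\mathbf P^n$ we have $E=\mathcal O(1)^{n+1}$, and (7) is Ancona's sequence for one hypersurface.

The next proposition bounds the line subbundles of these kernels. It does not require the hypersurfaces to be smooth.

**Proposition 5.** *Suppose $\dim Y\le2n$. Let $x_0,\dots,x_n\in H^0(Y,L)$ have common zero locus $B$. Let $q\ge0$ and $d_1,\dots,d_n\ge(q+1)\Delta(n)$. Then there are sections $G_i\in H^0(Y,L^{d_i})$, vanishing on $B$, with the following property.*

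*Let $f:C\to Y\setminus B$ be a morphism from a smooth connected projective curve. Let $\mathcal N_1,\dots,\mathcal N_n\subset f^*E$ be line subbundles such that $\delta G_i=0$ for all $\delta\in\mathcal N_i$. Then*
$$-\sum_{i=1}^n\deg\mathcal N_i\ \ge\ n(q+3)\deg f^*L.$$

*Proof.* Substitute the sections $x_0,\dots,x_n$ into the polynomials of Theorem D. This gives sections $P_i,Q_i\in H^0(L^J)$. Write $d_i=4nJr_i+\epsilon_i$ with $1\le\epsilon_i\le4nJ$. Since $4nJ\le2^{17}(2n)^3$,
$$r_i\ge\frac{d_i}{8nJ}\ge(q+1)2^{17}(2n)^{92}.\tag{8}$$
Fix $i$ and drop it from the notation for the moment. Put
$$G=\sum_{j=0}^{4n}A_jM_j,\qquad M_j=P^{rj}Q^{r(4n-j)},\qquad A_j\in H^0(L^\epsilon).$$
This section vanishes on $B$.

**Choice of the coefficients.** Let $P(y)Q(y)\ne0$ and $0\ne\delta\in E_y$. For each $j$, the linear functional $A\mapsto\delta(AM_j)$ on $H^0(L^\epsilon)$ is nonzero. Indeed, if $\delta$ is a multiple of the Euler field, take $A(y)\ne0$. Otherwise, very ampleness provides $A$ with $A(y)=0$ and $\delta A\ne0$.

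The equations $\delta(A_jM_j)=0$, for $0\le j\le4n$, therefore impose $4n+1$ independent conditions on $(A_j)$. But $\dim\mathbf P(E)=2\dim Y\le4n$. So we can fix general $A_j$ such that, for every nonzero $\delta$ over $\{PQ\ne0\}$, some $\delta(A_jM_j)$ is nonzero.

**The estimate for one pencil.** Put $H=\deg f^*L$ and $\tau=-\deg\mathcal N$. We claim that
$$r\,h(f^*P,f^*Q)\le\tau+(4n+2)JH.\tag{9}$$
Since $\mathcal N$ admits a nonzero map to $f^*L$, we have $\tau+H\ge0$. This proves (9) when $f^*P=0$ or $f^*Q=0$, because the left side is then zero.

Otherwise, consider the maps
$$\theta_j(\delta)=PQ\,\delta A_j+rA_j\big(jQ\,\delta P+(4n-j)P\,\delta Q\big).$$
Restricted to $\mathcal N$, they are sections of $\mathcal N^{-1}\otimes f^*L^{\epsilon+2J}$. They satisfy $\theta_j(\delta)M_j=PQ\,\delta(A_jM_j)$. By the choice of the $A_j$, they are not all zero. The equation $\delta G=0$ on $\mathcal N$ becomes
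$$\sum_{j=0}^{4n}\theta_jw^j=0,\qquad w=(f^*P/f^*Q)^r.$$
Thus $\theta$ is a hyperplane through the point $w$ of the Veronese curve of degree $4n$. By (H2) and (H1),
$$r\,h(f^*P,f^*Q)=h(w,1)\le h(\theta)\le\tau+(\epsilon+2J)H.$$
This proves (9).

**Summation.** Since $f(C)$ avoids $B$, we have $h(f^*x)=H$. Sum (9) over $i$, and use (8) and Theorem D:
$$\sum_i\tau_i+n(4n+2)JH\ \ge\ (q+1)2^{17}(2n)^4H.$$
Since $n(4n+2)J\le3\cdot2^{15}(2n)^4$, we obtain
$$\sum_i\tau_i\ge(q+1)2^{15}(2n)^4H\ge n(q+3)H.\qquad∎$$

## 6. Proofs of Theorems A and B

We use openness of ampleness [Laz, Theorem 1.2.17]. For a proper morphism, a line bundle that is ample on one fibre is ample on all fibres over a Zariski neighbourhood. Neither flatness nor smoothness is required.

### Proof of Theorem A

The conclusion is an open condition on smooth complete intersections, so one example suffices. Reorder the degrees so that $d_1,\dots,d_n\ge(q+1)\Delta(n)$. Replace $M$ by its intersection with general hypersurfaces of the remaining degrees. We may thus assume that $c=n$ and $\dim M=2n$.

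For $F=(F_i)\in\prod_iH^0(M,L^{d_i})$, put
$$Z_F=\{(y,[v])\in\mathbf P(T_M):F_i(y)=0,\ dF_i(v)=0\text{ for all }i\}.$$
These are the fibres of a proper family. For general $F$ we have $Z_F=\mathbf P(T_X)$. It therefore suffices to find one $F$ for which $\xi-qL$ is ample on $Z_F$. Since $\Omega_M\otimes L^2$ is globally generated, $\xi+2L$ is nef and $\xi+3L$ is ample on $\mathbf P(T_M)$.

Choose $2n+1$ sections $x_0,\dots,x_n,z_1,\dots,z_n$ of $L$ without common zeros. Take $G_i$ from Proposition 5, with $Y=M$, and put
$$F_i=z_i^{d_i}+G_i.$$
On $B$ we have $F_i=z_i^{d_i}$. So the common zero locus of the $F_i$ avoids $B$.

Let $C\to Z_F$ be the normalization of an irreducible curve, and let $f:C\to M$ be its projection. Put $H=\deg f^*L$ and $\tau=\xi\cdot C$. The curve defines a line subbundle of $f^*T_M$ of degree $-\tau$. Its preimage $V\subset f^*E$ has rank $2$ and degree $-\tau$, and it annihilates every $F_i$.

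For each $i$, consider the map $V\to f^*L$ given by $\delta\mapsto\delta z_i$.

- If it is nonzero, let $\mathcal N_i$ be its kernel. Then $-\deg\mathcal N_i\le\tau+H$.
- If it is zero, let $\mathcal N_i$ be the Euler line. Then $-\deg\mathcal N_i=0\le\tau+2H$.

In both cases $\mathcal N_i$ annihilates $F_i$ and $z_i$, and hence $G_i$. Proposition 5 gives
$$n(\tau+2H)\ge n(q+3)H.$$
So $\xi-(q+1)L$ is nef on $Z_F$. The class $\xi-qL$ is a strict convex combination of this nef class and the ample class $\xi+3L$. It is therefore ample on $Z_F$. ∎

### Proof of Theorem B

First consider $n$ of the degrees, say $d_1,\dots,d_n$. For $G=(G_i)\in\prod_{i\le n}H^0(Y,L^{d_i})$, put
$$Z'_G=\{(y,[\delta_1],\dots,[\delta_n]):\delta_iG_i=0\text{ for all }i\}\subset\mathbf P(E)\times_Y\dots\times_Y\mathbf P(E).$$
Let $\xi_i$ be the tautological class of the $i$-th factor. Since $E^\vee\otimes L$ is globally generated, $\sum\xi_i+2nL$ is ample on the fibre product.

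Choose $x_0,\dots,x_n\in H^0(L)$ without common zeros, and take $G$ from Proposition 5 with $q=0$. Then $\sum\xi_i-3nL$ is nef on $Z'_G$, so $\sum\xi_i-nL$ is ample there. By openness and (7), for general $D_1,\dots,D_n$ the class $\sum\xi_i-nL$ is ample on
$$\mathbf P(T_Y(-\log D_1))\times_Y\dots\times_Y\mathbf P(T_Y(-\log D_n)).$$
Now take $D=\sum_{i=1}^cD_i$ general. It has simple normal crossings, and the preceding statement holds for every set of $n$ components.

Let $[w]\in\mathbf P(T_Y(-\log D))\setminus R$ lie over $y$. Choose local coordinates in which the components through $y$ are $\{z_i=0\}$ for $i\in S$. Write
$$w=\sum_{i\in S}\lambda_i\,z_i\partial_i+\sum_{j\notin S}v_j\,\partial_j.$$
Since $[w]\notin R$, either some $v_j$ is nonzero or $n$ of the $\lambda_i$ are nonzero. In both cases there is a set $I$ of $n$ components such that $w$ has nonzero image $w_i\in T_Y(-\log D_i)_y$ for every $i\in I$.

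By the ampleness just proved, for large $m$ there is a section of
$$\bigotimes_{i\in I}\operatorname{Sym}^m\Omega_Y(\log D_i)\otimes L^{-mn}$$
that does not vanish at $(w_i)_{i\in I}$. Its image under multiplication is a section of $\operatorname{Sym}^{mn}\Omega_Y(\log D)\otimes L^{-mn}$ that does not vanish at $w$. Hence the stable base locus of $\xi-L$ satisfies
$$\mathbf B(\xi-L)\subset R.\tag{10}$$

Choose an integer $k>0$ such that $\xi+kL$ is ample. The identity $(k+1)\xi=(\xi+kL)+k(\xi-L)$ then gives $\mathbf B_+(\xi)\subset R$. Conversely, for $0<|I|<n$ the variety $R_I$ is covered by curves of $\xi$-degree zero, lying in the slices $D_I\times\{\mathrm{pt}\}$. So $R\subset\mathbf B_+(\xi)$. ∎

As a by-product, these arrangements are recovered from their unstable curves, in analogy with [Ang].

**Corollary 6.** *In Theorem B, assume $n\ge2$. An irreducible curve lies in $D$ if and only if the pullback of $T_Y(-\log D)$ to its normalization has a nonzero section. Consequently, $D$ is the only simple normal crossing divisor on $Y$ whose logarithmic bundle is isomorphic to $\Omega_Y(\log D)$.*

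*Proof.* For a curve in $D$, the residue provides a section. For a curve not contained in $D$, a nonzero section would give a lift of $\xi$-degree at most $0$ that is not contained in $R$. This contradicts (10).

If $D'$ has an isomorphic logarithmic bundle, then every curve in $D'$ lies in $D$, so $D'\le D$. Comparing determinants gives $D'\sim D$, and hence $D'=D$. ∎

## 7. The lower bound

**Proof of Proposition C.** Let $X$ be the complete intersection and $H$ its hyperplane class. Put $e=d-1$ and $m=2n-1=\dim\mathbf P(T_X)$. Since $\xi$ is ample and $H$ is nef, the polynomial
$$\varphi(t)=(\xi+tH)^m/\deg X$$
has nonnegative coefficients and positive constant term.

Put $\sigma_j=(\xi+H)^{m-j}H^j/\deg X$. The Euler and normal sequences give
$$c(T_X(-1))^{-1}=(1-H)(1+eH)^n,$$
and $\sigma_j$ is the coefficient of $H^{n-j}$ in this expression. Thus
$$\sigma_0=e^{n-1}(e-n),\qquad\sigma_1=ne^{n-2}\Big(e-\frac{n-1}2\Big),\qquad\sigma_2=\binom n2e^{n-3}\Big(e-\frac{n-2}3\Big).$$
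Since $\sigma_0>0$, we have $e>n$. The inequality of arithmetic and geometric means gives
$$(e-n)\Big(e-\frac{n-2}3\Big)\le\Big(e-\frac{2n-1}3\Big)^2\le\Big(e-\frac{n-1}2\Big)^2.$$
Hence $2\sigma_0\sigma_2<\sigma_1^2$.

We have $\varphi'''\ge0$ on $[0,1]$. Taylor's formula at $t=1$ therefore gives, for $0\le y\le1$,
$$0<\varphi(1-y)\le\sigma_0-m\sigma_1y+\tfrac12m^2\sigma_2y^2 .$$
At $y_0=2\sigma_0/(m\sigma_1)>0$, the right side equals $\sigma_0(2\sigma_0\sigma_2/\sigma_1^2-1)$, which is negative. So $y_0>1$. Since $\sigma_0/\sigma_1<e/n$, this gives $2e>mn$, that is, $d>n^2-\frac n2+1$. ∎
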